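\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\kk}{\mathbf k}
\newcommand{\PP}{\mathbf P}
\newcommand{\TT}{\mathbf T}
\newcommand{\cf}{\mathcal F}
\newcommand{\cm}{\mathcal M}
\newcommand{\co}{\mathcal O}
\newcommand{\cw}{\mathcal W}
\newcommand{\cl}{\mathcal L}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
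\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\title{Modular forms modulo $p$: freeness of the Hecke algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every prime $p$ and every level prime to $p$, the Hecke algebra of modular forms mod~$p$ is a free module of finite rank over a power series ring $\F_p[[x,y]]$, with $x=T_\ell-2$ and $y=T_{\ell'}-2$ for suitable primes $\ell,\ell'$ (Theorem~\ref{main}). It is thus Cohen--Macaulay of dimension~$2$, whatever the residual representations. The $p$-adic Hecke algebra is likewise free of finite rank over $\Z_p[[w,x,y]]$.
\end{abstract}

\section{Notation}

Fix a prime $p$, an integer $N\geqslant1$ prime to $p$, and a group $\Gamma$ with $\Gamma_1(N)\subset\Gamma\subset\Gamma_0(N)$. Let $\cm\subset\F_p[[q]]$ be the algebra spanned by the modular forms mod $p$ on $\Gamma$, in the sense of Katz, of all weights. Put
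\[
\cf=\{f\in\cm:\ a_n(f)=0\text{ whenever }p\mid n\}.
\]
Since $U_p$ preserves $\cm$ and $U_p(f^p)=f$, we have $\cm=\cf\oplus\cm^p$. Both summands are stable under the operators $T_n$, $p\nmid n$. Here $T_\ell$ means $U_\ell$ if $\ell\mid N$. For a prime $\ell\nmid Np$ we put $S_\ell=T_\ell^2-T_{\ell^2}$; in weight $k$ this is $\ell^{k-1}\langle\ell\rangle$.

The \emph{Hecke algebra} $A$ is the projective limit of the algebras generated by these $T_n$ on the finite stable subspaces of $\cf$. The $T_n$ with $(n,Np)=1$ generate a closed subalgebra $A^\circ$, the \emph{shallow} Hecke algebra. As $a_1(T_nf)=a_n(f)$, the pairing $(a,f)\mapsto a_1(af)$ identifies $A$ with the dual of $\cf$. A closed ideal $\fb$ is then the orthogonal of $\cf[\fb]$, the space of forms killed by $\fb$.

When $p=2$ and $N=1$, Nicolas and Serre \cite{NS2} proved that $A=\F_2[[T_3,T_5]]$. Their theorem is extended to all $p$ and $N$ in \S\ref{structure}.

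We write $v$ for the $p$-adic valuation, with $v(p)=1$ and $|p|=1/p$, and $G_K$ for the absolute Galois group of a field $K$.

\section{Expansions at the supersingular points}\label{ss}

Let $E_0$ be a supersingular elliptic curve over $\overline\F_p$ and let $D=\End(E_0)\otimes\Q$. The endomorphisms of the formal group $\widehat E_0$ form the maximal order $\co$ of $D_p=D\otimes\Q_p$. Put $G=\co^\times/(1+p\Z_p)$.

Let $Y$ be the set of isomorphism classes of triples $(E,\alpha,\iota)$, where $E$ is supersingular, $\alpha$ is a $\Gamma$-structure on $E$, and $\iota:\widehat E\to\widehat E_0$ is an isomorphism taken modulo $1+p\Z_p$. This is an adelic double coset space for $D^\times$, as in \cite{Se}. It is a finite union of orbits $G/F$, where the finite group $F$ is the image of $\mathrm{Aut}(E,\alpha)$.

An isogeny of degree prime to $p$ transports $\iota$. On functions on $Y$, we define $T_\ell$ as $1/\ell$ times the sum over the $\ell$-isogenies (those whose kernel does not meet $\alpha$, if $\ell\mid N$). We define $S_\ell$ as $1/\ell$ times the operator given by the isogeny $\ell:E\to E$. These operators commute with one another and with $G$. By transposition they act on the modules of measures
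\[
\PP=\Z_p[[Y]],\qquad P=\PP/p\PP .
\]
We identify a continuous function on $Y$ with the linear form that it defines on $\PP$.

Write $\co=\Z_{p^2}\oplus\Pi\Z_{p^2}$ with $\Pi^2=p$. Choose bases $\xi_1,\xi_2$ of $\Pi\Z_{p^2}$ and $\xi_3$ of $\Z_{p^2}/\Z_p$. Let $H\subset G$ be the image of $1+p^\nu\co$, where $\nu$ is a fixed large integer. It is a uniform open normal subgroup, with basis $g_i=\exp(p^\nu\xi_i)$. Put
\[
b_i=g_i-1,\qquad b^\alpha=b_1^{\alpha_1}b_2^{\alpha_2}b_3^{\alpha_3},\qquad \Lambda=\F_p[[H]].
\]
Let $\fN$ and $\n$ be the maximal ideals of $\Z_p[[H]]$ and $\Lambda$. Representatives $s_1,\dots,s_h$ of the $H$-orbits in $Y$ form a basis of $\PP$ over $\Z_p[[H]]$.

We shall use the following facts from Lazard's theory; see \cite[Ch.~7]{DDMS} and \cite{Ve}.
\begin{itemize}
\item The ideal $\fN^m$ consists of the series $\sum\lambda_\alpha b^\alpha$ with $\lambda_\alpha\in\Z_p$ and $v(\lambda_\alpha)+|\alpha|\geqslant m$. The ring $\Z_p[[H]]$ is noetherian, and $\fN$ has the Artin--Rees property.
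\item We have $\gr\Lambda=\F_p[X_1,X_2,X_3]$, where $X_i$ is the class of $b_i$. The dimension and the multiplicity of a finitely generated $\Lambda$-module $Z$ are those of $\gr Z$. They behave in exact sequences as in commutative algebra, and
\begin{equation}\label{grade}
\Ext^i_\Lambda(Z,\Lambda)=0\quad\text{for } i<3-\dim Z .
\end{equation}
\end{itemize}

Let $\kk$ be a finite field over which the triples $(E,\alpha,\iota)$ and their isogenies are all defined. (Use the models over $\F_{p^2}$ with Frobenius $-p$.) The universal deformation of $\widehat E_0$ in characteristic $p$ has base $\kk[[u]]$. Adjoining to $\kk((u))$ a $(p-1)$-th root of the Hasse invariant gives a field $L=\kk((t))$, on which $G$ acts continuously. The action is faithful. Indeed, the generic fibre of the deformation has height~$1$, so that only $\Z_p^\times$ acts trivially on $\kk[[u]]$; and $\Z_p^\times$ acts on the root through a faithful character of $\F_p^\times$.

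By Igusa's theorem, $\cm$ is the ring of functions on the coarse Igusa curve $I$ of level $\Gamma$ which are regular outside the supersingular points; see \cite{Gr}. These points correspond to the orbits $G/F$ of $Y$. By the Serre--Tate theorem, the completed function field of $I_\kk$ at such a point is $L^F$. Expansion at these points thus gives an injection
\[
\cm\otimes\kk\longrightarrow\prod L^F=\Hom_G(P,L).
\]
It commutes with the $T_\ell$ and the $S_\ell$, because an isogeny of degree prime to $p$ lifts uniquely to the deformations and is an isomorphism on formal groups. For an integer $c$, put
\[
W=L/(L^p+t^c\kk[[t]]),\qquad \cw=\Hom_G(P,W)=\prod W^F .
\]

\begin{lemma}\label{cofinite}
If $c$ is large, the map $\cf\otimes\kk\to\cw$ is injective and has finite cokernel.
\end{lemma}

\begin{proof}
If $f$ lies in the kernel, then $df$ is a regular differential on $I_\kk$ with zeros of high order. Hence $df=0$. So $f$ is a $p$-th power, and $f=0$.

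The spaces $\cf\otimes\kk$ and $\cm\otimes\kk$ have the same image in $\cw$. By Riemann--Roch, it has finite index in the image of $\prod L^F$. Put $X=(L^p+t^c\kk[[t]])/L^p$. As $H^1(F,L^p)=0$, the cokernel of $L^F\to W^F$ embeds in $H^1(F,X)$. This is a finitely generated module over the discrete valuation ring $\kk[[t^p]]^F$. It is torsion because $H^1(F,L/L^p)=0$, and so it is finite.
\end{proof}

We fix such a $c$ and regard $\cf$ as a subspace of $\cw$.

\begin{lemma}\label{faithful}
If $\tau\in\End_G(P)$ has finite image on $\cw$, then $\tau=0$.
\end{lemma}

\begin{proof}
Let $s\in Y$, and let $\mu$ be the restriction of the measure $\tau(s)$ to an orbit $G/F$. As $\phi$ runs over $L^F$, the integrals $\mu(\phi)=\int g\phi\,d\mu(g)$ take finitely many values in $W$. Their derivatives $\mu(\phi)'$ with respect to $t$ are therefore bounded.

Let $\pi$ be a uniformizer of $L^F$. Take $\phi=\pi^{1+pj-e}$, with $j\geqslant0$ and $e=(|\kk|-1)p^m$. We have $(g\pi/\pi)^e\equiv1\bmod t^{p^m}$ for all $g$. Hence
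\[
\int(g\pi)^{pj}(g\pi)'\,d\mu(g)=\lim_{m\to\infty}\pi^e\mu(\phi)'=0 .
\]
The map $g\mapsto(g\pi)^p$ embeds $G/F$ in $L$, since $G$ acts faithfully. Polynomials are dense among the continuous $L$-valued functions on a compact subset of $L$, by \cite{Kap}. Finally $(g\pi)'$ never vanishes, because $L/L^F$ is separable. So $\mu=0$.
\end{proof}

\begin{proposition}\label{basic}
\begin{enumerate}
\item[\rm a)] The closed subalgebra of $\End_G(P)$ generated by the $T_\ell$ and the $S_\ell$ is isomorphic to $A$.
\item[\rm b)] Let $\fb,\fb'$ be ideals of $A$, with $\fb$ finitely generated. If $\fb'P\subset\fb P$, then $\fb'\subset\fb$.
\item[\rm c)] The ring $A$ is a finite product of complete noetherian local rings. Its radical $\m$ is open and consists of the elements which are locally nilpotent on $\cf$. Some power of $\m$ maps $P$ into $\n P$.
\item[\rm d)] No nonzero element of $A$ is killed by $\m$. Equivalently, $\m\cf=\cf$.
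\end{enumerate}
\end{proposition}

\begin{proof}
a) This subalgebra maps onto $A$ by compactness. The map is injective by Lemmas \ref{cofinite} and \ref{faithful}.

b) An element of $\cw$ is killed by $\fb$ if and only if it vanishes on $\fb P$. Thus $\cf[\fb]\subset\cf[\fb']$. Since $\fb$ is closed, we conclude by duality.

c) The $a\in A$ with $aP\subset\n P$ form an open ideal whose powers tend to $0$. Its radical is therefore $\m$, and it is the set of topologically nilpotent elements. Since $P$ is a noetherian $\Lambda$-module, $\m P=\fb P$ for some finitely generated ideal $\fb\subset\m$. By b), $\m=\fb$. The assertions follow.

d) Such an element maps $\cf$ into the finite space $\cf[\m]$. Apply the two lemmas again.
\end{proof}

\noindent\emph{Remarks.}
1) By a), the algebra $A$ acts on all of $\cm$. Defining it by means of $\cm$, as many authors do, gives the same ring.

2) The comparison of eigenvalues mod $p$ with those of $D^\times$ is due to Serre \cite{Se}. A $p$-adic analogue of a) was proved by Howe \cite{Ho}. Assertion c) is well known; it is usually deduced from deformation theory.

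\section{A bound for the Sen operator}\label{sen}

Let $K$ be a finite extension of $\Q_p$, and let $J$ be the augmentation ideal of $\Z_p[[G_K]]$. Let $V$ be a free $\Z_p$-module of finite rank with a continuous action of $G_K$. We give $V\otimes\mathbf C_p$ the norm defined by the lattice $V$.

Let $\Theta$ be the Sen operator of $V\otimes\mathbf C_p$; see \cite{Sen}. It is functorial in $V$ and does not change when $K$ is enlarged. If $V$ is Hodge--Tate, $\Theta$ is semisimple and its eigenvalues are the weights, the cyclotomic character $\chi$ having weight~$1$.

\begin{proposition}\label{senbound}
There is a constant $c_K\geqslant1$ such that $\|\Theta\|\leqslant c_Kn$ whenever $J^nV\subset pV$.
\end{proposition}

\begin{proof}
We follow the method of Tate and Sen, as presented in \cite[\S3]{BC}, with constants which tend to $0$ along the cyclotomic tower.

a) \emph{The tower.} Put $K_m=K(\mu_{p^m})$, and let $e_m$ be its absolute ramification index. For large $m$, the extension $K_\infty/K_m$ is totally ramified with group $1+p^m\Z_p$. By \cite[\S3.1]{Ta}, the different of $K_{m+1}/K_m$ has valuation $1+O(p^{-m})$, and the normalized trace $R_m:\widehat K_\infty\to K_m$ lowers valuations by at most $O(p^{-m})$.

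The ramification break $i$ of $K_{r+1}/K_r$ therefore satisfies $i/e_{r+1}=1/(p-1)+O(p^{-r})$. Fix a large $r\geqslant2$ for which this exceeds $1/(p(p-1))$, and replace $K$ by $K_r$. Let $\gamma\in\Gal(K_\infty/K)$ correspond to $1+p^r$, and put $\delta_m=p^{r-m}/(p-1)$. For $m>r$, the first break of the cyclic extension $K_m/K$ is again $i$. Hence
\begin{equation}\label{break}
v(\gamma a-a)\geqslant v(a)+i/e_m>v(a)+\delta_m\qquad(a\in K_m^\times).
\end{equation}
Let $\zeta$ be a root of unity of order $p^{j+1}$, with $j>r$. For $a\in K_j$ we have
\[
(\gamma-1)(\zeta a)=\zeta\bigl((\zeta^{p^r}-1)\gamma a+(\gamma a-a)\bigr),\qquad v(\zeta^{p^r}-1)=\delta_j .
\]
So $\gamma-1$ is bijective on $\zeta K_j$ and raises valuations there by exactly $\delta_j$. Now $\ker R_m$ is the closure of a direct sum of spaces $\zeta K_j$ with $j\geqslant m$, and the projection on such a space is $a\mapsto\zeta R_j(\zeta^{-1}a)$. We conclude that, for $m>r$, the operator $\gamma-1$ is invertible on $\ker R_m$. Its inverse and $R_m$ lower valuations by at most $\varepsilon_m=c_0p^{-m}$, where $c_0$ depends only on $K$. We may suppose that $\varepsilon_m\geqslant\delta_m$.

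b) \emph{A second norm.} Put $\eta=1/(2n)$. Choose a basis $(f_i)$ of $V$ whose reduction is adapted to the filtration $J^a(V/pV)$. Let $n_i<n$ be the largest $a$ such that $f_i\in J^aV+pV$. Define
\[
v'\Bigl(\sum a_if_i\Bigr)=\min\,(v(a_i)+n_i\eta).
\]
We also write $v'$ for the resulting operator valuation on matrices. It differs from the usual one by at most $1/2$. It is computed entry by entry, so the estimates of a) apply to it. The matrices $U_g$ of the elements of $G_K$ satisfy $v'(U_g-1)\geqslant\eta$.

Put $\varepsilon=\eta/10$, and let $m>r$ be minimal with $\varepsilon_m\leqslant\varepsilon$. Then $p^m=O(n)$.

c) \emph{Descent to $K_m$.} We change the basis of $V\otimes\mathbf C_p$ by matrices $B$ with $v'(B-1)>0$. This preserves $v'$ and replaces the cocycle $U_g$ by $B^{-1}U_g\,g(B)$.

Suppose that $v'(U_g-1)\geqslant a\geqslant\eta$ on $G_{K_\infty}$. Choose an open subgroup $G'$ of $G_{K_\infty}$ on which $v'(U_g-1)\geqslant a+1+\varepsilon$. By \cite[\S3.2]{Ta}, the fixed field of $G'$ contains an element $\beta$ with trace $1$ over $K_\infty$ and with $v(\beta)\geqslant-\varepsilon$. Take $B=\sum g(\beta)U_g$, summed over representatives of $G_{K_\infty}/G'$. Then $v'(B-1)\geqslant a-\varepsilon$, and for the new cocycle $a$ is replaced by $a+1$. In the limit the cocycle is trivial on $G_{K_\infty}$. The matrix $U=U_\gamma$ then has entries in $\widehat K_\infty$, and $v'(U-1)\geqslant9\varepsilon$.

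Write $U=1+U_1+U_2$, where $U_1$ has entries in $K_m$ and $U_2$ has entries in $\ker R_m$. Both satisfy $v'\geqslant8\varepsilon$. Put $X=(1-\gamma)^{-1}U_2$. Then
\[
(1+X)^{-1}U(1+\gamma X)=1+U_1+(1+X)^{-1}\bigl((U_1+U_2)\gamma X-XU_1\bigr).
\]
The last term has $v'\geqslant v'(U_2)+7\varepsilon$. So this change of basis raises $v'(U_2)$ by at least $6\varepsilon$ and keeps $v'(U_1)\geqslant8\varepsilon$. In the limit, $U$ has entries in $K_m$ and $v'(U-1)\geqslant8\varepsilon\geqslant\delta_m$.

d) \emph{Conclusion.} By \eqref{break}, the operator $\gamma-1$ raises $v'$ by at least $\delta_m$ on the $K_m$-span of the final basis. Passing from an operator to its $p$-th power changes such a bound $\delta$ into $\min(p\delta,\delta+1)$. So the $K_m$-linear operator $\gamma'=\gamma^{p^{m-r+1}}$ satisfies $v'(\gamma'-1)\geqslant p/(p-1)$. By definition $\Theta=\log\gamma'/\log\chi(\gamma')$, and the denominator has valuation $m+1$. Thus $v'(\Theta)\geqslant-m$, and $\|\Theta\|\leqslant p^{m+1/2}=O(n)$.
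\end{proof}

\begin{corollary}\label{sencor}
Given $M$ and $j$, there is an integer $n_0$ with the following property. Suppose that $n\geqslant n_0$, that $J^nV\subset pV$, and that $z\in V$ satisfies $J^jz\subset p^MV$. Then $\|\Theta z\|\leqslant2c_Kn\,p^{-M}$.
\end{corollary}

\begin{proof}
The group $G_K$ is topologically finitely generated. So its image $\Delta$ in $\Z_p[[G_K]]/(p^M,J^j)$ is a finite $p$-group. Put $V_0=\Z_p[\Delta]$, and choose $n_0$ with $J^{n_0}V_0\subset pV_0$. There is an equivariant map $\phi:V_0\to V/p^MV$ with $\phi(1)=z$. The lattice
\[
V'=\{(a,b)\in V_0\oplus V:\ b\equiv\phi(a)\bmod p^M\}
\]
is an extension of $V_0$ by $p^MV$. Hence $J^{2n}V'\subset pV'$, and the norm that $V'$ induces on $V\otimes\mathbf C_p$ is $p^M\|\cdot\|$. The Sen operator of $V_0$ is zero, so $\Theta(1,z)=(0,\Theta z)$. Apply the proposition to $V'$.
\end{proof}

\section{The Casimir operator and the dimension of $P/\m P$}\label{casimir}

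The reduced trace identifies the dual of $\co/\Z_p$ with the elements of trace $0$ in $\Pi^{-1}\co$. On this lattice, in the coordinates given by the $\xi_i$, the invariant form $p\cdot\mathrm{Nrd}$ is $Q(X_1,X_2)+pu_0X_3^2$. Here $u_0\in\Z_p^\times$, and the binary form $Q$ is anisotropic mod $p$. The Lie algebra of $H$ has the basis $\partial_i=\log(1+b_i)$. It therefore has a Casimir element
\[
C=Q(\partial_1,\partial_2)+pu_0\partial_3^2+(\text{a linear form in the }\partial_i)=\sum c_\alpha b^\alpha ,
\]
where $\partial_1$ is written to the left of $\partial_2$.

Let $Q(\,\cdot\,;\,\cdot\,)$ be the polar form of $Q$. Define $\sigma_0,\sigma_1\in\F_p[X_1,X_2]$ by
\[
\sigma_0=Q(X_1,X_2),\qquad \sigma_1=Q(X_1,X_2\,;X_1^p,X_2^p).
\]
Over $\overline\F_p$, the two isotropic lines of $Q$ are exchanged by Frobenius and are not orthogonal. So $\sigma_0$ and $\sigma_1$ have no common zero except $(0,0)$. For $e=2m+i$, with $i\in\{0,1\}$, put $\sigma_e=\sigma_i^{p^m}$. Its degree is $d_e=p^m+p^{m+i}$. Note that $d_e^2\leqslant4p^{e+1}$ and that $d_{e+1}-d_e\to\infty$.

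\begin{lemma}\label{symbol}
Let $e$ be large. Then $p^ec_\alpha$ lies in $\Z_p$ for $|\alpha|<d_{e+1}$, and in $p\Z_p$ for $|\alpha|<d_e$. Moreover $\sum_{|\alpha|=d_e}p^ec_\alpha X^\alpha\equiv\sigma_e\pmod p$.
\end{lemma}

\begin{proof}
The product $\partial_i\partial_j$ is the sum of the terms $(-1)^{a+a'}b_i^ab_j^{a'}/aa'$. If $v(aa')\geqslant e$, then $a+a'\geqslant d_e$, with equality only when $\{a,a'\}=\{p^{\lfloor e/2\rfloor},p^{\lceil e/2\rceil}\}$. This proves the three assertions for $Q(\partial_1,\partial_2)$. In degrees $<d_{e+1}$, the coefficients of $p\partial_3^2$ have valuation $>-e$, and those of the linear form have valuation $\geqslant-e/2-O(1)$.
\end{proof}

We now relate $C$ to the Sen operator. For $n\geqslant0$, let $\cl(n)$ be the module of continuous functions $f:Y\to\Z_p$ such that
\[
f(\fN^{n+i}\PP)\subset p^i\Z_p\quad\text{for all }i\geqslant0 .
\]
It is stable under $\End_G(\PP)$. The numbers $f(b^\alpha s_i)$ are the Mahler coefficients of the function $z\mapsto f(g_1^{z_1}g_2^{z_2}g_3^{z_3}s_i)$, and the condition says that they have valuation $\geqslant|\alpha|-n$. Such an $f$ is locally analytic, and
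\begin{equation}\label{Cf}
(Cf)(s_i)=\sum c_\alpha f(b^\alpha s_i).
\end{equation}

Call $f$ \emph{polynomial} if almost all its Mahler coefficients vanish. Call it \emph{algebraic} if, on each $H$-orbit, it is the restriction of a regular function on the algebraic group $D_p^\times/\Q_p^\times$.

\begin{lemma}\label{approx}
For every $m$, a polynomial function is congruent modulo $p^m\cl(0)$ to an algebraic function.
\end{lemma}

\begin{proof}
We work on one orbit. Choose regular functions $\psi_1,\psi_2,\psi_3$ which vanish at $1$ and whose differentials there are dual to the $\xi_i$. Put $w_i=pz_i$. As $\nu$ is large, the restriction of $p^{1-\nu}\psi_i$ to $H$ lies in $w_i+p\Z_p\langle w_1,w_2,w_3\rangle$. These three functions therefore generate $\Z_p\langle w_1,w_2,w_3\rangle$ topologically. This ring is contained in $\cl(0)$, and it contains a nonzero multiple of each polynomial.
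\end{proof}

Let $\TT\subset\End_G(\PP)$ be the closed subalgebra generated by the $T_\ell$ and $S_\ell$ with $\ell\nmid Np$. It maps onto $A^\circ$. The algebraic functions are dense, so $\TT$ acts faithfully on them.

These functions are classical automorphic forms on $D^\times$. Over $\overline\Q_p$, they are sums of eigenvectors of $\TT$ on which the Lie algebra acts through $\mathrm{Sym}^{k-2}$, with $k\geqslant2$ even; for each $k$ these span a space of finite dimension. By the theorems of Jacquet--Langlands, Deligne and Faltings \cite{Fa}, each system of eigenvalues gives a representation $\rho:G_\Q\to\mathrm{GL}_2(\overline\Q_p)$ with the following properties. It is unramified outside $Np$. The trace and the determinant of $\rho(\mathrm{Frob}_\ell)$ are the eigenvalues of $T_\ell$ and $S_\ell$. It is Hodge--Tate at $p$, with weights differing by $k-1$. (For forms which factor through the reduced norm, $\rho$ is a sum of two characters.)

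The operator $\ell S_\ell$ depends only on $\ell\bmod Np$. So $\chi\det\rho$ has finite order, and the weights are $(-1\pm(k-1))/2$. Consequently
\begin{equation}\label{theta}
\Theta^2+\Theta=k(k-2)/4\quad\text{on }\rho .
\end{equation}
This number is also the eigenvalue of $\lambda C$, for a constant $\lambda\in\Q_p^\times$ independent of $k$.

The compact ring $\TT$ embeds in $\prod_\rho\overline\Q_p$. By Chebotarev's theorem, the traces and determinants of the $\rho$ define continuous maps $\tr,\det:G_\Q\to\TT$. Let $K$ be a finite extension of $\Q_p$, so large that
\[
(\tr g-2)\PP\subset\fN\PP\quad\text{and}\quad\det g\in1+p\Z_p\qquad\text{for all }g\in G_K .
\]
Let $\gamma_1,\dots,\gamma_r$ be topological generators of $G_K$. Let $\fa$ be the ideal of $\TT$ generated by $p$, the $\tr\gamma_i-2$ and the $\tr(\gamma_i\gamma_j)-2$. Then $\fa\PP\subset\fN\PP$.

\begin{proposition}\label{small}
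There is a constant $c_1$ with the following property. Let $M$ and $j$ be given, and let $n$ be large enough in terms of $M$ and $j$. If $f\in\cl(n)$ is polynomial and $\fa^jf\equiv0\pmod{p^M}$, then $|(Cf)(s_i)|\leqslant c_1p^{-M}n^2$ for all $i$.
\end{proposition}

\begin{proof}
By Lemma \ref{approx} and \eqref{Cf}, it is enough to prove this for algebraic $f$ instead of polynomial $f$. Let $\mathcal S$ be a finite-dimensional space of algebraic functions which contains $f$ and is stable under $\TT$ and $C$. Put $\cl=\mathcal S\cap\cl(n+M)$. From $\fa\PP\subset\fN\PP$ we get the first of the inclusions
\begin{equation}\label{nilp}
\fa^{n+M+1}\cl\subset p\cl,\qquad \fa^jf\subset p^M\cl .
\end{equation}
The second holds because an element of $\cl(n)$ which vanishes mod $p^M$ lies in $p^M\cl(n+M)$.

Let $\mathcal E$ be the $\TT$-subalgebra of $\prod_\rho M_2(\overline\Q_p)$ generated by the elements $u_i=\gamma_i-1$. We have
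\begin{align*}
u_i^2&=\tr(u_i)u_i-\det u_i,\\
u_iu_j+u_ju_i&=\tr(u_i)u_j+\tr(u_j)u_i+\tr(u_iu_j)-\tr(u_i)\tr(u_j),
\end{align*}
and all the coefficients on the right lie in $\fa$. So $\mathcal E$ is a finite $\TT$-module. Being compact, it contains the image of $G_K$. Also $\mathcal E/\fa\mathcal E$ is a quotient of an exterior algebra on the $u_i$, so the image of $J^{r+1}$ lies in $\fa\mathcal E$.

Write $\mathcal S\otimes\overline\Q_p=\bigoplus\mathcal S_\rho$. Let $\mathcal E$ act by left multiplication on $\bigoplus M_2(\overline\Q_p)\otimes\mathcal S_\rho$. Inside this space put $V=\mathcal E\cdot(1\otimes\cl)$ and $z=1\otimes f$. Then $V$ is free of finite rank over $\Z_p$, and \eqref{nilp} gives
\[
J^{n'}V\subset pV,\qquad J^{(r+1)j}z\subset p^MV,\qquad\text{where }n'=(r+1)(n+M+1).
\]
By \eqref{theta}, we have $1\otimes\lambda Cf=(\Theta+1)\Theta z$. By Proposition \ref{senbound} and Corollary \ref{sencor}, this vector has norm at most $2c_K^2n'^2p^{-M}$. The trace maps $V$ into $\cl$ and sends $1\otimes Cf$ to $2Cf$. The elements of $\cl$ take values in $\Z_p$, and $n'\leqslant2(r+1)n$ when $n>M$. So we may take $c_1=8c_K^2(r+1)^2/|2\lambda|$.
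\end{proof}

\begin{theorem}\label{gk}
The $\Lambda$-module $P/\fa P$ has dimension at most $1$. The same is therefore true of its quotient $P/\m P$.
\end{theorem}

\begin{proof}
Put $Z=P/\fa P$. Since $\sigma_0$ and $\sigma_1$ vanish together only on the $X_3$-axis, it is enough to show that $\sigma_e$ kills $\gr Z$ for all large $e$.

Fix $M\geqslant1$ with $p^M>16pc_1$. The generators of $\fa$ commute with $H$, so $\bigoplus\fa^j\PP$ is a finitely generated module over a polynomial ring over $\Z_p[[H]]$. The usual Artin--Rees argument then gives a $j$ such that
\[
p^{M-1}\PP\cap\fa^j\PP\subset p^{M-1}\fa\PP .
\]
Put $P'=\PP/(\fa^j\PP+p^M\PP)$ and $P''=p^{M-1}P'$. The rule $p^{M-1}\mu\mapsto\mu$ defines a surjection $P''\to Z$. By the Artin--Rees property of $\fN$, there is an integer $d'\geqslant1$ such that
\[
P''\cap\fN^{d+d'}P'\subset\fN^{d+1}P''\quad\text{for all }d.
\]

Now let $e$ be large, and put $d=d_e$ and $n=d+d'$. Then $n\leqslant d_{e+1}$ and $n\leqslant2d$. Suppose that $\sigma_es_i\neq0$ in $\gr Z$. There is then a linear form $f_0:Z/\n^{d+1}Z\to\F_p$ which takes the value $1$ on $\sigma_es_i$.

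Regard $p^{M-1}f_0$ as a homomorphism $P''\to\Z/p^M\Z$. It vanishes on $P''\cap\fN^nP'$. As $\Z/p^M\Z$ is injective over itself, it extends to $P'/\fN^nP'$. The extension is a function $Y\to\Z/p^M\Z$ which lifts $f_0$ and is killed by $\fa^j$. Its Mahler coefficients vanish in degrees $\geqslant n$. Lifting the other coefficients to $\Z_p$, we obtain a polynomial function $f\in\cl(n)$ with
\[
f\equiv f_0\pmod p,\qquad\fa^jf\equiv0\pmod{p^M}.
\]
The Mahler coefficients of $f$ are divisible by $p$ in degrees $>d$, and are zero in degrees $\geqslant d_{e+1}$. So \eqref{Cf} and Lemma \ref{symbol} give $p^e(Cf)(s_i)\equiv1\pmod p$. By Proposition \ref{small},
\[
d^2/(4p)\leqslant p^e=|(Cf)(s_i)|\leqslant4c_1p^{-M}d^2 .
\]
This contradicts the choice of $M$.
\end{proof}

\noindent\emph{Remark.}
Under genericity hypotheses on the residual representation, bounds of this kind were obtained by Pa\v sk\=unas \cite{Pa} and by Hu and Wang \cite{HW}. The idea of bounding such dimensions by means of an infinitesimal character comes from Dospinescu, Pa\v sk\=unas and Schraen \cite{DPS2}, who also related that character to the Sen operator \cite{DPS1}. For $p>2$, Sorgdrager \cite{So} used symbols of the Casimir element, as in Lemma \ref{symbol}, to get the bound $1$ for admissible Banach representations of $D_p^\times$ with an infinitesimal character. A representation mod $p$ has no such character, and Proposition \ref{small} takes its place.

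\section{The dimension and the depth of $A$}

\begin{lemma}\label{avoid}
Let $Z$ be a finitely generated $\Lambda$-module on which $A$ acts $\Lambda$-linearly. If $\dim Z\leqslant\delta$ and $\dim Z/\m Z<\delta$, there is an $x\in\m$ with $\dim Z/xZ<\delta$.
\end{lemma}

\begin{proof}
Work modulo the modules of dimension $<\delta$. Then $Z$ has finite length, and $\m Z=Z$. By Fitting's lemma, $Z$ is a direct sum of nonzero $A$-stable objects $Z_i$ on which each element of $A$ is nilpotent or invertible. The elements which are nilpotent on $Z_i$ form a prime ideal $\fp_i$. Since $\m$ is finitely generated and $\m Z_i=Z_i$, no $\fp_i$ contains $\m$. Choose $x\in\m$ outside all the $\fp_i$.
\end{proof}

The next lemma rests on the fact that $H$ has no representation with infinite image over a local field of characteristic $p$. This is known (compare \cite{Pi}), and we include a short argument.

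\begin{lemma}\label{nilpotent}
Let $Z$ be a finitely generated $\Lambda$-module of dimension $\leqslant1$. Every topologically nilpotent endomorphism $z$ of $Z$ is nilpotent.
\end{lemma}

\begin{proof}
After dividing by the kernel of a high power of $z$, we may assume that $z$ is injective. We must show that $Z=0$. By additivity of multiplicities, $Z/zZ$ is finite. So $Z$ is free of some finite rank $r$ over $\F_p[[z]]$.

Replacing $H$ by some $H^{p^a}$, we may assume that it acts trivially mod $z$. Then $H^{p^m}$, which consists of $p^m$-th powers, acts trivially mod $z^{p^m}$. Let $g,g'\in H$. Since $[H^{p^m},H^{p^m}]\subset H^{p^{2m}}$, the matrices $g^{p^m}$ and $g'^{p^m}$ commute mod $z^{p^{2m}}$.

For $p^m\geqslant r$, the matrix $g^{p^m}$ is diagonalizable over an algebraic closure of $\F_p((z))$, and its spectral projectors do not depend on $m$. By Lagrange interpolation, they are polynomials in $g^{p^m}$ whose coefficients have $z$-adic valuation $\geqslant-O(p^m)$. Letting $m\to\infty$, we see that the projectors of $g$ commute with those of $g'$. So $H^{p^m}$ acts through an abelian group when $p^m\geqslant r$. Its commutator subgroup is open. Hence $H$ acts through a finite group, $Z$ is finite, and $r=0$.
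\end{proof}

\begin{proposition}\label{dim}
\begin{enumerate}
\item[\rm a)] The Krull dimension of $A$ is at most $2$.
\item[\rm b)] If $\mathcal U$ is an open subgroup of $G_\Q$, the elements $\tr g-2$, $g\in\mathcal U$, generate an open ideal of $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\fb$ be an ideal of $A$ with $\dim P/\fb P\leqslant1$. By Lemma \ref{nilpotent}, a power of $\m$ kills $P/\fb P$. By Proposition \ref{basic}\,b), that power is contained in $\fb$.

Theorem \ref{gk} and two applications of Lemma \ref{avoid} give $x,y\in\m$ with $\dim P/(x,y)P\leqslant1$. Taking $\fb=(x,y)$ proves a). For b), choose $K$ in \S\ref{casimir} with $G_K\subset\mathcal U$, and take $\fb=\fa A$.
\end{proof}

\begin{proposition}\label{depth}
Every $A$-linear map $\phi:\m\to A$ is the multiplication by a unique element of $A$. In other words, every local factor of $A$ has depth at least $2$.
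\end{proposition}

\begin{proof}
Uniqueness is Proposition \ref{basic}\,d). By Theorem \ref{gk} and Lemma \ref{avoid}, some $x\in\m$ has a torsion cokernel on the free module $P$. This $x$ is injective on $P$.

Suppose that $\sum a_i\mu_i=0$, with $a_i\in\m$ and $\mu_i\in P$. Then $x\sum\phi(a_i)\mu_i=\phi(x)\sum a_i\mu_i=0$. So the rule $\sum a_i\mu_i\mapsto\sum\phi(a_i)\mu_i$ defines a $G$-equivariant map $\m P\to P$.

By Theorem \ref{gk} and \eqref{grade}, the restriction map
\[
\Hom_\Lambda(P,P)\longrightarrow\Hom_\Lambda(\m P,P)
\]
is bijective. Our map thus extends uniquely to an endomorphism $\tau$ of $P$. By uniqueness, $\tau$ commutes with $G$, and $a\tau=\tau a=\phi(a)$ for all $a\in\m$.

On $\cw$ we therefore have $\tau(af)=\phi(a)f$. Since $\cf=\m\cf$, it follows that $\tau$ preserves $\cf$. Let $b\in A$ correspond to the linear form $f\mapsto a_1(\tau f)$ on $\cf$. Then $a_1(\phi(a)f)=a_1(\tau af)=a_1(baf)$ for all $f\in\cf$. Hence $\phi(a)=ba$.
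\end{proof}

\section{Structure of the algebra $A$}\label{structure}

\begin{theorem}\label{main}
Let $p$, $N$ and $\Gamma$ be as in \S1.
\begin{enumerate}
\item[\rm a)] Every local factor of $A$ is a Cohen--Macaulay ring of dimension $2$.
\item[\rm b)] Let $x,y\in A$ be locally nilpotent on $\cf$, with a common kernel of finite dimension $r$. Then $A$ is a free module of rank $r$ over the power series ring $\F_p[[x,y]]$.
\item[\rm c)] There are infinitely many pairs of primes $\ell,\ell'$, not dividing $Np$, such that $x=T_\ell-2$ and $y=T_{\ell'}-2$ satisfy the hypotheses of {\rm b)}.
\end{enumerate}
\end{theorem}

\begin{proof}
Assertion a) follows from Propositions \ref{dim} and \ref{depth}.

In b), the hypotheses say that $x,y\in\m$ and that $A/(x,y)$ has dimension $r$ over $\F_p$. So $x,y$ is a system of parameters in each local factor. By a) it is a regular sequence. Hence the finite $\F_p[[x,y]]$-module $A$ is free, of rank $r$.

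For c), let $\fp_1,\dots,\fp_m$ be non-maximal prime ideals of $A$. We claim that, for infinitely many $\ell$, the element $T_\ell-2$ lies in $\m$ and in no $\fp_i$.

The $5\times5$ determinants $\det(\tr(g_ag'_b))$ vanish, since they vanish for each $\rho$. So the constants and the functions $g\mapsto\tr(g_0g)\bmod\fp_i$, with $g_0\in G_\Q$, span a space of finite dimension over the fraction field of $A/\fp_i$. We can therefore find an open subgroup $\mathcal U$ of $G_\Q$ such that, for every $i$, a function in this space which vanishes near $1$ vanishes on $\mathcal U$. We may also assume that $\tr g-2\in\m$ on $\mathcal U$.

Consider the closed set $\{g\in\mathcal U:\tr g-2\in\fp_i\}$. If it had an interior point, it would be all of $\mathcal U$, by translation. This is excluded by Proposition \ref{dim}\,b). So these $m$ sets do not cover $\mathcal U$. Their complement is open, and the claim follows from Chebotarev's theorem.

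Apply the claim to the minimal primes of $A$ to find $\ell$. Then apply it to the primes which are minimal over $T_\ell-2$ to find $\ell'$. By a), none of these ideals is maximal, and the resulting quotient $A/(x,y)$ is finite.
\end{proof}

\begin{corollary}\label{shallow}
Every irreducible component of $\operatorname{Spec}A^\circ$ has dimension $2$, and there is no embedded component. A local factor of $A$ or of $A^\circ$ is a power series ring in two variables as soon as its maximal ideal has two generators.
\end{corollary}

\begin{proof}
With $x,y$ as in c), we have $\F_p[[x,y]]\subset A^\circ\subset A$. So $A^\circ$ is finite and torsion-free over $\F_p[[x,y]]$. The last assertion follows because all the local factors have dimension $2$.
\end{proof}

\noindent\emph{Example.}
Let $p=2$ and $N=1$. By \cite{NS1}, the operators $T_3$ and $T_5$ are locally nilpotent, and their common kernel in $\cf$ is the line spanned by $\Delta$. So b) applies with $r=1$, and gives back the theorem of \cite{NS2}.

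\medskip
\noindent\emph{Remarks.}
1) For $p\geqslant5$, Bella\"iche and Khare \cite{BK} (in level $1$) and Deo \cite{De} (in level $N$) proved that the local factors of $A^\circ$ have dimension at least $2$. They obtained equality, and in many cases a power series ring, under hypotheses on the residual representation, such as unobstructedness or conditions of Taylor--Wiles type. The case $p=3$, $N=1$ was completed by Medvedovsky \cite{Me}. Truong \cite{Tr} has a related lower bound for $p\geqslant5$, under a hypothesis of finite length. For $p=2,3$, the lower bound itself is listed as open in most levels in \cite{DM}. The expectation that the dimension is always $2$ is recorded in \cite[\S10.1]{Be}.

2) One cannot replace ``Cohen--Macaulay'' by ``regular'' in a), nor add ``reduced''. For $p=2$ and $\Gamma=\Gamma_0(3)$ or $\Gamma_0(5)$, the ring $A^\circ$ has nonzero nilpotent elements, by work of Monsky and of Deo and Medvedovsky; see \cite{DM}.

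3) The proof does not decide whether $A$ is Gorenstein for $N=1$ and every $p$. It gives no bound for $\ell$ and $\ell'$.

\section{A basis of $\cf$ adapted to $x$ and $y$}

Let $x$, $y$ and $r$ be as in Theorem \ref{main}\,b).

\begin{theorem}
The space $\cf$ has a basis $m_i(a,b)$, indexed by $1\leqslant i\leqslant r$ and $a,b\geqslant0$, such that
\[
x\,m_i(a,b)=m_i(a-1,b),\qquad y\,m_i(a,b)=m_i(a,b-1).
\]
Here $m_i(a,b)$ means $0$ if $a$ or $b$ is negative.
\end{theorem}

\begin{proof}
Let $e_1,\dots,e_r$ be a basis of $A$ over $\F_p[[x,y]]$. The space $\cf$ is the continuous dual of $A$. Take the basis dual to the topological basis $x^ay^be_i$.
\end{proof}

This generalizes the basis of \cite[\S6]{NS2}. The following corollary can be read off from it, or from Theorem \ref{main} by duality.

\begin{corollary}
Every nonzero element of $\F_p[[x,y]]$ is surjective on $\cf$. Given $f,g\in\cf$, the equations $xh=f$ and $yh=g$ have a common solution $h\in\cf$ if and only if $yf=xg$.
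\end{corollary}

\section{Passage to $p$-adic forms}

Let $\mathbb V$ be Katz's ring of $p$-adic modular functions on $\Gamma$, holomorphic at the cusps; see \cite{Ka} and \cite[Ch.~3]{Hi}. It is $p$-adically complete and torsion-free, and the classical forms span a dense subspace of $\mathbb V[1/p]$. The ring $\mathbb V/p$ is the ring of functions on the ordinary Igusa tower, and it embeds in $\F_p[[q]]$. Each $z\in\Z_p^\times$ acts by an operator $[z]$, equal to $z^k$ in weight $k$. The invariants of $1+p\Z_p$ in $\mathbb V/p$ are $\cm$.

The kernel $\mathbb V^0$ of $U_p$ is a direct summand of $\mathbb V$, compatibly with the $[z]$ and the $T_n$, $p\nmid n$, because $f(q)\mapsto f(q^p)$ is a section of $U_p$. Define $\mathbb A$ and $\mathbb A^\circ$ as in \S1, with $\mathbb V^0\otimes\Q_p/\Z_p$ in place of $\cf$. The pairing $a_1(af)$ identifies $\mathbb A$ with the Pontryagin dual of this module.

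The ring $\mathbb A^\circ$ is the usual $p$-adic Hecke algebra of level $\Gamma$, since deleting from an eigenform the coefficients of index divisible by $p$ does not change its eigenvalues. It contains the $[z]$, since $[\ell]=\ell S_\ell$ for primes $\ell\neq p$ with $\ell\equiv1\bmod N$. Put $w=[1+2p]-1$. Let $x=T_\ell-2$ and $y=T_{\ell'}-2$, with $\ell,\ell'$ as in Theorem \ref{main}\,c).

\begin{theorem}\label{padic}
The algebra $\mathbb A$ is a free module of finite rank over $\Z_p[[w,x,y]]$.
\end{theorem}

\begin{proof}
The torsion-free group $1+2p\Z_p$ acts freely on the Igusa tower, which is affine. So its $H^1$ with values in $\mathbb V/p$ vanishes; that is, $w$ is surjective on $\mathbb V/p$. By duality, $p,w$ is a regular sequence in $\mathbb A$, and $\mathbb A/(p,w)$ is dual to the kernel $\cf'$ of $w$ on $\mathbb V^0/p$.

If $p$ is odd, or if $-1\in\Gamma$, then $\cf'=\cf$. In the remaining case the whole group $\Z_2^\times$ acts freely, because ordinary curves in characteristic $2$ have no automorphisms other than $\pm1$ and the cusps of odd level are regular. The trace of an \'etale double cover then gives an exact sequence $0\to\cf\to\cf'\to\cf\to0$.

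In all cases, Theorem \ref{main} shows that $\mathbb A/(p,w)$ is free of finite rank over $\F_p[[x,y]]$. So $p,w,x,y$ is a regular sequence of topologically nilpotent elements of the compact ring $\mathbb A$, with finite quotient. The theorem follows.
\end{proof}

\begin{corollary}
The ring $\mathbb A$ is Cohen--Macaulay, and every irreducible component of $\operatorname{Spec}\mathbb A^\circ$ has dimension $4$.
\end{corollary}

This is proved like Corollary \ref{shallow}.

\medskip
\noindent\emph{Remark.}
The assertion on the dimension is a conjecture of Emerton \cite{Em}. The lower bound comes from the infinite fern of Gouv\^ea and Mazur, and the case $p=2$ of the equality is proved in \cite{OA}. Neither result is used here.

\end{document}
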